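# Homological rigidity for isotropic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an isotropic simple algebraic group of rank $r$ over a field $F$ of characteristic zero. We filter its building by types. We deduce that, in degrees below $r$, the cohomology of $G(F)$ with coefficients in an algebraic representation differs from that of a current algebra only by terms which are independent of the representation. This yields a vanishing theorem for groups of all types, and a stability range for symplectic groups which is uniform in the coefficients. In degree one we remove the condition on the rank, and so prove the conjecture of Borel and Tits on abstract homomorphisms in characteristic zero.

## 0 Introduction

What is the homology of a simple algebraic group over a field, regarded as an abstract group? For classical groups and trivial coefficients, stability theorems such as those of Sah [Sa] and Essert [Es] reduce this question to K-theory in degrees up to roughly the rank. Essert suggests that there should be results for all reductive groups. For twisted coefficients much less is known. The general stability theorems [vdK], [RW] concern classical groups, and they require the rank to be large compared with the representation.

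For a cocompact lattice in a simple Lie group, the cohomology of every non-trivial irreducible finite-dimensional representation of the Lie group vanishes below the real rank [BW, Chapter VII]. This cannot hold literally for $G(F)$, since a derivation of $F$ produces a class in $H^1(G(F);\mathfrak g)$. We show that, below the rank, derivations and their higher order analogues account for the whole difference.

Throughout, $F$ is a field of characteristic zero and $G$ is a simply connected, absolutely almost simple $F$-group of $F$-rank $r\ge1$. We write $G^+$ for the subgroup of $G(F)$ generated by its unipotent elements, and we fix a group
$$G^+\le\Gamma\le G(F).$$
If $G$ is split, then $G^+=G(F)$. Coefficients are vector spaces over an algebraically closed field $k$ of characteristic zero.

**Vanishing and stability results.** An embedding $\sigma:F\to k$ gives a $k$-group $G_\sigma$ with Lie algebra $\mathfrak g_\sigma$. An irreducible representation $V$ of $G_\sigma$ then gives a $\Gamma$-module $V^\sigma$. The *depth* $\delta(V)$ is the least $p$ such that $V$ occurs in $\mathfrak g_\sigma^{\otimes p}$, or $\infty$ if there is none.

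**Theorem 3.2 (Vanishing).** *Let $\sigma_1,\dots,\sigma_s$ be distinct embeddings, where $s\ge1$, and let $V_j$ be a non-trivial irreducible representation of $G_{\sigma_j}$. Then*
$$H_d(\Gamma;V_1^{\sigma_1}\otimes\dots\otimes V_s^{\sigma_s})=0\quad\text{for } d<\min\bigl(r,\ \delta(V_1)+\dots+\delta(V_s)\bigr).$$
*If $F$ is algebraic over $\mathbb Q$, these groups vanish for all $d<r$.*

In particular, for fixed $\sigma$ only finitely many irreducible representations have any homology below the rank. The bound by the depth cannot be improved. If $\theta$ is the highest root, we show in Theorem 3.3 that
$$H_p(\Gamma;V_{p\theta}^\sigma)\cong\Omega^p_{F/\mathbb Q}\otimes_{F,\sigma}k\qquad(1\le p<r).$$

For number fields, automorphic methods apply in all degrees [BFG]. For general fields, the closest results known to us are low-degree computations with adjoint coefficients by Dupont and Sah [DS] and Cathelineau [Ca], and stable computations with polynomial coefficients, as in [Dj].

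Using Essert's theorem for trivial coefficients, we also obtain the following.

**Theorem 3.4 (Uniform stability).** *For $n\ge2d+3$ and every partition $\lambda$, the map*
$$H_d(\mathrm{Sp}_{2n}(F);V_\lambda(n))\to H_d(\mathrm{Sp}_{2n+2}(F);V_\lambda(n+1))$$
*is an isomorphism.*

Ranges independent of $\lambda$ were found by Miller, Patzt, Petersen and Randal-Williams [MPPR] for mapping class groups and related families. They deduce them from Borel's vanishing theorem for arithmetic groups.

**Abstract representations.** Let $A$ be a finite-dimensional quotient of $k\otimes_{\mathbb Q}F$. Then $G(A)$ is the group of $k$-points of an algebraic group $G_A$, and there is a homomorphism $\Gamma\to G_A$. Borel and Tits classified the irreducible representations of $G^+$. They conjectured that all of its finite-dimensional representations come from groups $G_A$ [BT73, 8.19].

**Theorem 3.1 (Borel–Tits conjecture in characteristic zero).** *Every homomorphism $G^+\to\mathrm{GL}_n(k)$ is the composite of $G^+\to G_A$ with a morphism of algebraic groups $G_A\to\mathrm{GL}_n$, for some $A$.*

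This was proved by Lifschitz and A. Rapinchuk for split groups when the closure of the image has commutative unipotent radical [LR]. I. Rapinchuk proved it for split groups of rank at least two and for special linear groups of rank at least two over division algebras [Ra11], [Ra13]. Certain unitary groups are treated in [RR]. We know of no earlier proof for all isotropic groups.

**The spectral sequence.** Let $\mathbf G=\varprojlim_A G_A$. Its rational cohomology is computed by the current algebras $\mathfrak g\otimes_FA$. Theorem 3.1 says that $G^+$ and $\mathbf G$ have the same $H^1$ with finite-dimensional coefficients. This fails in higher degrees, because the cohomology of $\Gamma$ also detects K-theory. Our main theorem says that the discrepancy is independent of the coefficients.

**Theorem 2.4 (Homological rigidity).** *Let $F$ be finitely generated over $\mathbb Q$. There are vector spaces $\mathcal H^q$ with $\mathcal H^0=k$, and for each finite-dimensional rational $\mathbf G$-module $M$ a first-quadrant spectral sequence converging to $H^{p+q}(\Gamma;M)$, such that*
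$$E_2^{p,q}=H^p(\mathbf G;M)\otimes\mathcal H^q\qquad\text{for } q<r.$$

The proof tests $\Gamma$ against the injective hull of a non-trivial irreducible $\mathbf G$-module. A filtration of the building gives one term for each standard parabolic subgroup, placed in degree $j$ if the Levi subgroup has semisimple rank $j$. We then show that the unipotent radical contributes nothing below degree $r-j$. This takes two steps. The centre of the Levi subgroup kills all cochains which are not algebraic, and Kostant's theorem controls the weights of the remaining ones.

Several ingredients are borrowed. Essert filters the opposition complex by types, and complexes built from Steinberg modules go back to Quillen, see [SW]. Killing the homology of unipotent groups by scalars is a method of Suslin, see [NS]. The comparison of a group with its proalgebraic completions is studied in [Ha] and [KPT].

**Limitations.** We do not know whether the bound $q<r$ is sharp, and we do not compute the spaces $\mathcal H^q$. Anisotropic groups and fields of positive characteristic are not treated.

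The first part of the paper sets up the homological tools. The second part uses the building to prove Theorem 2.4. The third part contains Theorem 3.1 and the applications.

## 1 Homology

### 1.1 Current groups

Fix a maximal $F$-split torus $S$ of $G$, and simple relative roots $\alpha_i$ for $i\in\Pi=\{1,\dots,r\}$. For $J\subseteq\Pi$, let $P_J=L_J\ltimes U_J$ be the standard parabolic subgroup whose Levi subgroup has the simple roots $\alpha_j$, $j\in J$. Thus $P_\emptyset$ is minimal and $P_\Pi=G$. Write $U^+=U_\emptyset$, and let $U^-$ be the opposite group.

The group $G^+$ is perfect, it is generated by $U^+(F)$ and $U^-(F)$, and it is transitive on the parabolic $F$-subgroups of each type; see [Ti] and [BT73, §6].

The group $G$ contains a split semisimple subgroup with maximal torus $S$ [BT65, 7.2], and $\mathrm{SL}_2(F)$ is generated by unipotent elements. Hence every cocharacter of $S$ has a positive multiple which maps $F^\times$ into $G^+$. We fix cocharacters $\omega_i$ of $S$ with
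$$\langle\alpha_i,\omega_i\rangle>0,\qquad\langle\alpha_j,\omega_i\rangle=0\ \ (j\ne i),\qquad\omega_i(F^\times)\subseteq G^+.$$

**Definition 1.1.** Put $R=k\otimes_{\mathbb Q}F$. The letter $A$ always denotes a finite-dimensional quotient algebra of $R$. For an $F$-group $H$, let $H_A$ be the Weil restriction of $H\times_FA$ to $k$. Its Lie algebra is $\mathfrak h_A=\mathfrak h\otimes_FA$.

Each $A$ is a product of local algebras $(A_\sigma,\mathfrak m_\sigma)$, indexed by finitely many distinct embeddings $\sigma:F\to k$. The inclusion $k^\times\subseteq A^\times$ defines a torus $S_k\cong(k^\times)^r$ in $S_A\cong(A^\times)^r$. It contains the images of the elements $\omega_i(2)$.

**Lemma 1.2.**

1. *The images of $F^\times$, $U^\pm(F)$ and $G^+$ are Zariski dense in $(\mathbb G_m)_A$, $U^\pm_A$ and $G_A$, respectively.*
2. *We have $G_A=G_0\ltimes N$, where $N$ is unipotent and $G_0\cong\prod_\sigma G_\sigma$ contains $S_k$. Moreover $\mathfrak g_A\cong\bigoplus_\sigma\mathfrak g_\sigma\otimes_kA_\sigma$, and the Lie algebra of $N$ is $\mathfrak n=\bigoplus_\sigma\mathfrak g_\sigma\otimes_k\mathfrak m_\sigma$.*

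*Proof.* The image of $F$ in $A$ is a $\mathbb Q$-subspace which spans $A$ over $k$, so it is dense. This treats $F^\times$. Using the exponential map, it also treats $U^\pm(F)$. The subalgebras $\mathfrak u^\pm$ generate $\mathfrak g$, so the $\mathfrak u_A^\pm$ generate $\mathfrak g_A$. Since $G_A$ is connected, $G^+$ is dense.

For the second part we may assume that $A$ is local. The kernel $N$ of $G_A\to G_\sigma$ is unipotent, and the torus $S_k$ lies in a Levi subgroup $G_0$. The inclusion of its Lie algebra extends to a homomorphism of $A$-Lie algebras $\mathfrak g_\sigma\otimes_kA\to\mathfrak g_A$. This is an isomorphism modulo $\mathfrak m_\sigma$, hence an isomorphism. ∎

A *rational $\mathbf G$-module* is a union of finite-dimensional representations of groups $G_A$. The irreducible ones are the tensor products in Theorem 3.2, together with the trivial module. For irreducible $V$, rational cohomology is given by [Ho]
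$$H^p(\mathbf G;V)=\varinjlim_A\ \mathrm{Hom}_{G_0}\bigl(H_p(\mathfrak n),V\bigr).\tag{1}$$

Let $\mathcal I(V)$ be the injective hull of $V$ among rational $\mathbf G$-modules. For large $A$, its invariants under the kernel of $\mathbf G\to G_A$ form the injective hull $\mathcal I_A(V)$ of $V$ over $G_A$. Thus $\mathcal I(V)=\bigcup_A\mathcal I_A(V)$, and
$$\mathcal I_A(V)\cong\mathrm{Ind}_{G_0}^{G_A}V\cong k[N]\otimes V.\tag{2}$$
Here $N$ acts by left translation on $k[N]$, while $G_0$ acts by conjugation on $k[N]$ and as given on $V$.

### 1.2 A spectral sequence

**Definition 1.3.** For a rational $\mathbf G$-module $M$, put
$$H^q_f(\Gamma;M)=\varinjlim H^q(\Gamma;M'),$$
where $M'$ runs over the finite-dimensional submodules of $M$. Put $\mathcal H^q=H^q_f(\Gamma;k[\mathbf G])$, formed with the left regular representation. Right translation makes $\mathcal H^q$ a rational $\mathbf G$-module.

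By Lemma 1.2, we have $\mathcal H^0=k$.

**Proposition 1.4.** *For every rational $\mathbf G$-module $M$, there is a natural spectral sequence*
$$E_2^{p,q}=H^p(\mathbf G;M\otimes\mathcal H^q)\ \Rightarrow\ H_f^{p+q}(\Gamma;M).$$

*Proof.* The groups $H_f^*(\Gamma;M)$ are computed by the complex $\mathrm{Map}(\Gamma^*,k)\otimes M$ of cochains whose values span a finite-dimensional space. Let $\mathcal K$ be this complex for $k[\mathbf G]$. Under right translation it consists of injective $\mathbf G$-modules, and so does $\mathcal K\otimes M$. Since $(k[\mathbf G]\otimes M)^{\mathbf G}=M$, the complex $(\mathcal K\otimes M)^{\mathbf G}$ computes $H_f^*(\Gamma;M)$. Now take the hypercohomology spectral sequence. ∎

**Lemma 1.5.** *If $H^q_f(\Gamma;\mathcal I(V))=0$ for every non-trivial irreducible $V$, then $\mathbf G$ acts trivially on $\mathcal H^q$.*

*Proof.* The modules $\mathcal I(V)\otimes\mathcal H^j$ are injective. So Proposition 1.4 gives $H^q_f(\Gamma;\mathcal I(V))=(\mathcal I(V)\otimes\mathcal H^q)^{\mathbf G}$.

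Let $X\subseteq\mathcal H^q$ be a finite-dimensional submodule. Then $\mathrm{Hom}_{\mathbf G}(X^*,\mathcal I(V))=0$ for all non-trivial $V$. Hence all composition factors of $X$ are trivial. As the groups $G_A$ are perfect, $X$ is a trivial module. ∎

### 1.3 Unipotent groups

Let $U$ be a unipotent $F$-group, and put $\mathfrak u_R=\mathfrak u\otimes_FR=k\otimes_{\mathbb Q}\mathfrak u$. For a finite-dimensional representation $M$ of some $U_A$, let
$$C^*(M)=\mathrm{Hom}_k(\Lambda^*_k\mathfrak u_R,M)$$
be the Chevalley–Eilenberg complex. Let $C_c^*(M)$ be the subcomplex of those cochains which factor through some finite-dimensional quotient $\mathfrak u_{A'}$.

**Lemma 1.6.** *Suppose that a group $Y$ acts compatibly on $U$ and on $M$. Then there is an isomorphism, natural in $M$,*
$$H^n(Y\ltimes U(F);M)\cong\mathbb H^n(Y;C^*(M)).$$

*Proof.* We construct an equivariant quasi-isomorphism from $C^*(M)$ to the standard cochain complex of $U(F)$.

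Finitely many elements $u_0,\dots,u_b$ of $U(F)$ lie in $\exp\mathfrak v$, for a finite-dimensional $\mathbb Q$-subalgebra $\mathfrak v\subseteq\mathfrak u$. Define singular cubes in $\exp(\mathfrak v\otimes\mathbb R)$ by $c(u_0)=u_0$ and
$$c(u_0,\dots,u_b)(s_1,\dots,s_b)=u_0\exp\Bigl(s_1\log\bigl(u_0^{-1}\,c(u_1,\dots,u_b)(s_2,\dots,s_b)\bigr)\Bigr).$$
These maps are polynomial with rational coefficients. Up to degenerate faces, the boundary of such a cube is the usual alternating sum.

An element of $C^b(M)$ defines an equivariant $M$-valued polynomial $b$-form. Integrating it over the cubes is an algebraic operation, and it gives a chain map which is natural in $M$ and commutes with $Y$.

This map is dual to a map of homology complexes with coefficients in $M^*$. For lattices in $\exp\mathfrak v$, the latter is a quasi-isomorphism. For trivial coefficients this is Nomizu's theorem [No], and for unipotent coefficients it follows by the five lemma. Homology commutes with directed unions, so it is a quasi-isomorphism for $U(F)$. ∎

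The next lemma shows that finitely many scalars suffice to kill the cochains which are not algebraic. Suppose that $F=\mathbb Q(z_1,\dots,z_m)$. For $e\ge1$, let $Z_e\subseteq F^\times$ be the subgroup generated by the non-zero elements $z_j+c$, where $1\le j\le m$ and $c\in\{0,\dots,e+1\}$.

**Lemma 1.7.** *Suppose that $\mathbb G_m$ acts on $\mathfrak u$ with weights between $1$ and $a$, and that $Z_e$ acts linearly on $M$. If $ab\le e$, then*
$$H^*\bigl(Z_e;C^b(M)/C^b_c(M)\bigr)=0,$$
*and the groups $H^s(Z_e;C^b(M))$ are finite-dimensional.*

*Proof.* Write $Z=Z_e$, and let $R_b=R^{\otimes_kb}$. This is a noetherian ring.

The module $C^b(M)$ is a direct summand of $\mathrm{Hom}_k(\mathfrak u_R^{\otimes b},M)$. Choose an $F$-basis of weight vectors in $\mathfrak u$ and a $Z$-stable complete flag in $M$. This reduces the claim to the module $X=\mathrm{Hom}_k(R_b,k)$, on which $z^{-1}$ acts as multiplication by
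$$\chi(z)=\psi(z)\,z^{a_1}\otimes\dots\otimes z^{a_b}\in R_b.$$
Here $1\le a_i\le a$, and $\psi:Z\to k^\times$ is a character. The part $X_c$ corresponding to $C^b_c(M)$ is the sum of all finite-dimensional $R_b$-submodules of $X$.

Let $\mathfrak a\subseteq R_b$ be the ideal generated by the elements $\chi(z)-1$. We claim that $R_b/\mathfrak a$ is finite-dimensional. Let $k'\supseteq k$ be the residue field of a prime ideal containing $\mathfrak a$. It is generated over $k$ by the images of embeddings $\varphi_1,\dots,\varphi_b:F\to k'$, and $\prod_i\varphi_i(z)^{a_i}\in k$ for all $z\in Z$.

The monic polynomial $\prod_i(T+\varphi_i(z_j))^{a_i}$ has degree at most $e$. It takes values in $k$ at no fewer than $e+1$ integers. So it lies in $k[T]$, and its roots lie in $k$. Hence $k'=k$. All primes of the noetherian algebra $R_b/\mathfrak a$ therefore have residue field $k$, which proves the claim.

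The $R_b$-module $X$ is injective. Since $R_b$ is noetherian, so is $X_c$, being the direct sum of the $\mathfrak m$-power torsion submodules for the maximal ideals $\mathfrak m$ with residue field $k$. Hence $X/X_c$ is injective and has no non-zero finite-dimensional submodule.

For any injective $R_b$-module $X'$, we have
$$H^s(Z;X')=\mathrm{Hom}_{R_b}\bigl(\mathrm{Tor}_s^{k[Z]}(R_b,k),X'\bigr).$$
The Tor module is finitely generated and is annihilated by $\mathfrak a$, so it is finite-dimensional. Taking $X'=X/X_c$ and $X'=X$ gives the two assertions. ∎

## 2 Geometry

### 2.1 A filtration of the building

For $J\subseteq\Pi$, the spherical building of $L_J$ has rank $|J|$. Let $\mathrm{St}_J$ be its reduced homology in degree $|J|-1$, so that $\mathrm{St}_\emptyset=\mathbb Z$. This is a free abelian group and a module over $\Gamma_J=\Gamma\cap P_J(F)$. Both $U_J(F)$ and the centre of $L_J(F)$ act trivially on it.

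**Lemma 2.1.** *There is a spectral sequence, natural in the $\Gamma$-module $M$,*
$$E_1^{j,n}=\bigoplus_{|J|=j}H^n\bigl(\Gamma_J;\mathrm{Hom}(\mathrm{St}_J,M)\bigr)\ \Rightarrow\ H^{j+n}(\Gamma;M).$$

*Proof.* The poset of all parabolic $F$-subgroups has the largest element $G$, so it is contractible. Filter it by the size of the type.

The subposet strictly below $P_J$ realises the building of $L_J$. By the Solomon–Tits theorem it is a bouquet of $(|J|-1)$-spheres. So the $j$-th filtration quotient has reduced homology only in degree $j$, where it equals
$$B_j=\bigoplus_{|J|=j}\mathbb Z\Gamma\otimes_{\Gamma_J}\mathrm{St}_J.$$
We obtain an exact sequence $0\to B_r\to\dots\to B_0\to\mathbb Z\to0$. Apply $\mathrm{Ext}_\Gamma(-,M)$ and Shapiro's lemma. ∎

### 2.2 Weights

Fix a proper subset $J\subsetneq\Pi$. Put $\nu=\sum_{i\notin J}\omega_i$, and let $\mathfrak u$ be the Lie algebra of $U_J$. This is the sum of the root spaces on which $\nu$ is positive.

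**Proposition 2.2.** *Let $V$ be a non-trivial irreducible $G_A$-module, and let $n<r-|J|$. For every weight $\mu$ of $S_k$ on $H^n(\mathfrak u_A;\mathcal I_A(V))$, there is an $i\notin J$ with $\langle\mu,\omega_i\rangle>0$.*

*Proof.* Write $\mathfrak u_A=\mathfrak u_0\oplus\mathfrak n^+$, where $\mathfrak u_0=\mathfrak u_A\cap\mathfrak g_0$ and $\mathfrak n^+=\mathfrak u_A\cap\mathfrak n$. Then $\mathfrak n^+$ is an ideal of $\mathfrak u_A$, and $\mathfrak u_0$ is the nilradical of a parabolic subalgebra of $\mathfrak g_0$.

Let $\mathfrak n'\subseteq\mathfrak n$ be the subalgebra on which $\nu$ has non-positive weights. It is a complement to $\mathfrak n^+$. So multiplication gives an $S_k$-equivariant isomorphism of varieties $N^+\times N'\to N$ between the corresponding unipotent groups.

The cohomology $H^*(\mathfrak n^+;k[N^+])$ is the algebraic de Rham cohomology of an affine space. Hence $H^*(\mathfrak n^+;k[N])$ is concentrated in degree zero, where it equals $W=k[N^+\backslash N]$. By (2) and the Hochschild–Serre spectral sequence,
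$$H^n(\mathfrak u_A;\mathcal I_A(V))\cong H^n(\mathfrak u_0;W\otimes V).$$

All weights of $\mathfrak n'$ are non-positive on each $\omega_i$ with $i\notin J$. Since $W\cong k[N']$ as an $S_k$-module, all weights of $W$ are non-negative on these $\omega_i$. Furthermore, $W$ is a union of finite-dimensional modules which have $S_k$-stable flags with $\mathfrak u_0$ acting trivially on the quotients. It is therefore enough to prove the assertion for the weights of $H^n(\mathfrak u_0;V)$.

Choose a maximal torus of $G_0$ containing $S_k$, and positive roots compatible with the relative ones. Every simple root of $G_0$ then restricts on $S_k$ to zero or to one of the $\alpha_i$. Let $\lambda\ne0$ be the highest weight of $V$, and let $\rho$ be the half sum of the positive roots.

By Kostant's theorem [Ko], $H^n(\mathfrak u_0;V)$ is a sum of irreducible modules over the Levi subalgebra, with highest weights
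$$w(\lambda+\rho)-\rho,\qquad\ell(w)=n.$$
On such a summand, each central cocharacter $\omega_i$, $i\notin J$, has a single weight.

The difference between $\lambda$ and $w(\lambda+\rho)-\rho$ is a combination of the simple roots occurring in a reduced word for $w$. There are at most $n$ of these. As $n<|\Pi\setminus J|$, some $\omega_i$ with $i\notin J$ is orthogonal to all of them. Its weight on the summand is therefore $\langle\lambda,\omega_i\rangle$.

This number is positive. Indeed, $\omega_i$ is dominant and non-zero in every simple factor of $G_0$, and the inverse of an indecomposable Cartan matrix has positive entries. ∎

### 2.3 Parabolic subgroups

Now let $F$ be finitely generated, and keep $J$, $\nu$ and $\mathfrak u$ as above. Let $a$ be the largest weight of $\nu$ on $\mathfrak u$, and put $Z=Z_{ar}$. Let $Y$ be the group generated by $\nu(Z)$ and the elements $\omega_i(2)$, $i\notin J$.

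The group $Y$ is finitely generated, it is contained in $G^+$, and it is central in $L_J(F)$. Hence
$$Q_J=Y\ltimes U_J(F)$$
is a normal subgroup of $\Gamma_J$ which acts trivially on $\mathrm{St}_J$.

We call a direct system *essentially zero* if each of its terms maps to zero in some later term. Such systems are closed under subsystems, quotients and extensions, and they are preserved by additive functors.

**Proposition 2.3.** *Let $V$ be a non-trivial irreducible $\mathbf G$-module, and let $M$ run over the finite-dimensional submodules of $\mathcal I(V)$. For $n<r-|J|$, the system $H^n(Q_J;M)$ is essentially zero.*

*Proof.* The kernel of $\nu$ on $Z$ is finite, so $Z$ and $\nu(Z)$ have the same cohomology with our coefficients. Apply Lemma 1.7 and the Lyndon/Hochschild–Serre spectral sequence for $\nu(Z)\le Y$. For $b\le r$, we find that $C^b(M)/C_c^b(M)$ has no $Y$-cohomology, and that the groups $H^s(Y;C^b(M))$ are finite-dimensional. By Lemma 1.6,
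$$H^n(Q_J;M)\cong\mathbb H^n(Y;C_c^*(M)),$$
and this group is finite-dimensional. So it suffices to show that the colimit over $M$ vanishes.

The cohomology of the finitely generated abelian group $Y$ commutes with filtered colimits. Thus the colimit is the $n$-th hypercohomology of $Y$ with coefficients in
$$\varinjlim_A\ \mathrm{Hom}_k\bigl(\Lambda^*\mathfrak u_A,\mathcal I_A(V)\bigr).$$
In degrees at most $n$, the cohomology of this complex is a direct sum of joint eigenspaces of the elements $\omega_i(2)$, $i\notin J$. By Proposition 2.2, on each eigenspace one of these elements acts by a scalar different from $1$.

An element of $Y$ acts trivially on the cohomology of $Y$, so the eigenspaces have no $Y$-cohomology. Hence the hypercohomology vanishes in degree $n$. ∎

### 2.4 The main theorem

**Theorem 2.4 (Homological rigidity).** *Let $F$ be finitely generated over $\mathbb Q$. Then $\mathbf G$ acts trivially on $\mathcal H^q$ for $q<r$. Consequently, for every finite-dimensional rational $\mathbf G$-module $M$, there is a first-quadrant spectral sequence converging to $H^{p+q}(\Gamma;M)$ with*
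$$E_2^{p,q}=H^p(\mathbf G;M)\otimes\mathcal H^q\qquad\text{for } q<r.$$

*Proof.* Let $V$ be non-trivial and irreducible, and let $M$ run over the finite-dimensional submodules of $\mathcal I(V)$. For $J\ne\Pi$, there is a Lyndon/Hochschild–Serre spectral sequence
$$H^s\bigl(\Gamma_J/Q_J;\mathrm{Hom}(\mathrm{St}_J,H^n(Q_J;M))\bigr)\ \Rightarrow\ H^{s+n}\bigl(\Gamma_J;\mathrm{Hom}(\mathrm{St}_J,M)\bigr).$$
By Proposition 2.3, its abutment is essentially zero in degrees below $r-|J|$.

It follows that all terms of total degree below $r$ in Lemma 2.1 are essentially zero. The term $J=\Pi$ does not occur in these degrees. Hence $H^q_f(\Gamma;\mathcal I(V))=0$ for $q<r$. Now apply Lemma 1.5 and Proposition 1.4. ∎

## 3 Group theory

In this part, $F$ is again an arbitrary field of characteristic zero.

### 3.1 Abstract representations

In degree one, the big cell can take the place of the building, and no condition on the rank is needed.

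**Theorem 3.1.** *Every homomorphism $\pi:G^+\to\mathrm{GL}_n(k)$ is the composite of $G^+\to G_A$ with a morphism of algebraic groups $G_A\to\mathrm{GL}_n$, for some $A$.*

*Proof.* We may assume that $\pi$ is non-trivial. Put $\nu=\omega_1+\dots+\omega_r$, $t=\nu(2)$ and $L=L_\emptyset$.

*Step 1: the groups $\pi(U^\pm(F))$ are unipotent.* Let $X\in\mathfrak u^+$ have $\nu$-weight $a\ge1$. Conjugation by $t$ takes $\exp X$ to its $2^a$-th power. So raising to this power permutes the eigenvalues of $\pi(\exp X)$. They are therefore roots of unity, of order dividing an integer $c$ which depends only on $a$ and $n$. Applying this to $X/c$ shows that $\pi(\exp X)$ is unipotent.

These elements $\exp X$ generate $U^+(F)$. So the closure of $\pi(U^+(F))$ is a connected nilpotent group generated by unipotent elements, and hence is unipotent. The same argument applies to $U^-$, using $t^{-1}$.

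*Step 2: the choice of $A$.* A homomorphism of uniquely divisible nilpotent groups becomes a homomorphism of $\mathbb Q$-Lie algebras in logarithmic coordinates. Extending scalars, we obtain a $k$-linear homomorphism $\mathfrak u^+_R\to\mathfrak{gl}_n(k)$.

Its kernel is stable under $\nu(F^\times)$. In particular it is graded by $\nu$-weights, and its part of weight $a$ is stable under multiplication by $z^a$ for all $z\in F^\times$. The $a$-th powers span $F$ over $\mathbb Q$, as one sees by taking finite differences of $(z+c)^a$. So the kernel is an $R$-submodule of finite codimension. The annihilator of the quotient is then an ideal of finite codimension in $R$.

The same holds for $U^-$. Hence there is an $A$ such that the restrictions of $\pi$ to $U^\pm(F)$ come from morphisms $U_A^\pm\to\mathrm{GL}_n$.

Let $H$ be the closure of the image of $G^+$ in $G_A\times\mathrm{GL}_n$. By Lemma 1.2, the projection $H\to G_A$ is surjective. Let $K$ be its kernel. It suffices to prove that $K$ is trivial.

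*Step 3: the identity component $K^\circ$ is central.* Let $\tilde U^\pm$ and $\tilde L$ be the closures in $H$ of $U^\pm(F)$ and of $L(F)\cap G^+$. By Step 2, the groups $\tilde U^\pm$ project isomorphically onto $U_A^\pm$. They generate $H$, so $H$ is connected. It is perfect because $G^+$ is.

The elements of $G^+$ outside the big cell $U^-LU^+$ map into a proper closed subset of $G_A$. All the other elements lie in $U^-(F)\,(L(F)\cap G^+)\,U^+(F)$. Therefore $\tilde U^-\tilde L\tilde U^+$ is dense in $H$. As $\tilde L$ projects into $L_A$, we obtain
$$\dim G_A+\dim K=\dim H\le2\dim U_A^++\dim L_A+\dim(K\cap\tilde L).$$
Since $\dim G_A=2\dim U^+_A+\dim L_A$, this gives $K^\circ\subseteq\tilde L$. In particular, the image of $t$ centralises $K^\circ$.

The centraliser of $K^\circ$ is closed and normal in $H$. The normal closure of $t$ in $G^+$ contains the commutators $[t,\exp X]=\exp((2^a-1)X)$ for all $X$ of weight $a\neq0$, so it is all of $G^+$. Hence $K^\circ$ is central.

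*Step 4: the central extension is trivial.* The Lie algebra of $H$ is a perfect central extension of $\mathfrak g_A=\bigoplus_\sigma\mathfrak g_\sigma\otimes A_\sigma$. So it is a quotient of the universal central extension. By [Ka], the latter has kernel $\bigoplus_\sigma\Omega^1_{A_\sigma/k}/dA_\sigma$ and is given by the cocycle
$$(x\otimes f,\ y\otimes g)\mapsto\kappa(x,y)\,f\,dg,$$
where $\kappa$ is the Killing form.

Let $h_\sigma\in\mathfrak g_\sigma$ be the derivative of $\nu$. Then $\kappa(h_\sigma,h_\sigma)\ne0$. It follows that the Lie algebra of $K$ is spanned by the commutators of lifts of $h_\sigma\otimes f$ and $h_\sigma\otimes g$, for $f,g\in A_\sigma$.

The closure of $\nu(F^\times)$ in $H$ is commutative. By Lemma 1.2 it projects onto $\nu((\mathbb G_m)_A)$, whose Lie algebra is $\bigoplus_\sigma h_\sigma\otimes A_\sigma$. So all these commutators vanish, and $K$ is finite.

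Finally, $G_A$ is an extension of a simply connected semisimple group by a unipotent group. The isogeny $H\to G_A$ is therefore an isomorphism. ∎

**Remark.** The theorem remains true if $k$ is not algebraically closed. Steps 1 and 2 produce $A$ and $H$ over $k$, and the triviality of $K$ can be checked over an algebraic closure.

### 3.2 Vanishing and the first non-vanishing groups

We will use the following reduction. Choose a finitely generated subfield of $F$ over which $G$ is defined and $S$ is defined and split, and on which the given embeddings are distinct. Let $F'$ run over the finitely generated subfields containing it. Then $G$ has rank $r$ over $F'$, the group $\Gamma\cap G(F')$ contains $G(F')^+$, and $\Gamma$ is the directed union of these groups.

Homology commutes with such unions. Moreover $H_d(\Gamma;M)^*=H^d(\Gamma;M^*)$ for finite-dimensional $M$.

**Theorem 3.2.** *Let $V=V_1^{\sigma_1}\otimes\dots\otimes V_s^{\sigma_s}$, where $s\ge1$, the $\sigma_j$ are distinct, and the $V_j$ are non-trivial and irreducible. Then $H_d(\Gamma;V)=0$ for $d<\min(r,\sum_j\delta(V_j))$. If $F$ is algebraic over $\mathbb Q$, then $H_d(\Gamma;V)=0$ for all $d<r$.*

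*Proof.* We may assume that $F$ is finitely generated. As a $G_0$-module, $\mathfrak n$ is a sum of copies of the self-dual modules $\mathfrak g_\sigma$. So $V^*$ does not occur in $\Lambda^p\mathfrak n$ for $p<\sum_j\delta(V_j)$. By (1), we have $H^p(\mathbf G;V^*)=0$ for these $p$.

If $F$ is algebraic, then $R$ is a product of fields and $\mathfrak n=0$. In that case the vanishing holds for all $p$. In both cases, Theorem 2.4 finishes the proof. ∎

By Theorem 3.1, these modules $V$ are all the non-trivial irreducible finite-dimensional representations of $G^+$.

**Theorem 3.3.**

1. *Let $V_{p\theta}$ be the irreducible representation of $G_\sigma$ whose highest weight is $p$ times the highest root. For $1\le p<r$, we have*
$$H_p(\Gamma;V_{p\theta}^\sigma)\cong\Omega^p_{F/\mathbb Q}\otimes_{F,\sigma}k.$$
2. *Let $F$ be finitely generated, and let $V$ be an irreducible representation of $G^+$ of finite dimension. Suppose that $H^j(\mathbf G;V)=0$ for $j<p$. Then*
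$$H^d(\mathbf G;V)\to H^d(G^+;V)$$
*is an isomorphism for $d\le p+1$ and $d<r$.*

In particular, suppose that $F$ is finitely generated, $r\ge3$ and $V$ is non-trivial. Then every extension of the abstract group $G^+$ by $V$ is pulled back from an algebraic extension of some $G_A$.

*Proof.* (1) First let $F$ be finitely generated. The module $V=V_{p\theta}^\sigma$ is self-dual and has depth $p$. So Theorem 2.4 gives $H^p(\Gamma;V)\cong H^p(\mathbf G;V)$.

The weight $p\theta$ is maximal among the weights of $\Lambda^p\mathfrak n$. Hence the multiplicity space of $V$ in $H_p(\mathfrak n)$ is the weight space of $p\theta$. In $\Lambda^p\mathfrak n$ this weight space is $\Lambda^p(e_\theta\otimes\mathfrak m_\sigma)$, and it consists of cycles.

Every boundary in it is a sum of terms having a factor in $e_\theta\otimes\mathfrak m_\sigma^2$. Conversely, $r\ge2$, so we can write $\theta=\beta+\gamma$ with positive roots $\beta$ and $\gamma$. The root vectors $e_\beta$ and $e_\gamma$ commute with $e_\theta$. So the boundary of
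$$(e_\beta\otimes f)\wedge(e_\gamma\otimes g)\wedge(e_\theta\otimes f_2)\wedge\dots\wedge(e_\theta\otimes f_p)$$
is a non-zero multiple of $(e_\theta\otimes fg)\wedge(e_\theta\otimes f_2)\wedge\dots\wedge(e_\theta\otimes f_p)$.

The multiplicity space is therefore $\Lambda^p(\mathfrak m_\sigma/\mathfrak m_\sigma^2)$. For large $A$, this equals $\Omega^p_{F/\mathbb Q}\otimes_{F,\sigma}k$. Now use (1) and dualise.

The isomorphism does not depend on the choice of $G_0$, since Levi subgroups are conjugate under $N$. So it is natural in $F$, and the general case follows by taking colimits.

(2) Take $\Gamma=G^+$. We claim that $\mathcal H^1=0$. A class in $H^1(G^+;M)$, with $M\subseteq k[\mathbf G]$ finite-dimensional, is an extension of finite-dimensional $G^+$-modules. By Theorem 3.1 and Lemma 1.2, it is an extension of rational $\mathbf G$-modules. It therefore splits after pushing out to the injective module $k[\mathbf G]$. This proves the claim.

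Now apply Theorem 2.4. Among the rows $q<r$, the row $q=1$ vanishes, and so do the first $p$ columns. For $d\le p+1$ and $d<r$, the only remaining term of total degree $d$ is $E_2^{d,0}$, and no non-zero differential reaches it. ∎

### 3.3 Symplectic groups

Fix an embedding $F\to k$, and let $\Gamma_n=\mathrm{Sp}_{2n}(F)$ act on $W_n=k^{2n}$. Let $W_n^{\langle m\rangle}\subseteq W_n^{\otimes m}$ be the subspace of tensors killed by all contractions. For a partition $\lambda$ of $m$, let $V_\lambda(n)$ be its image under the Young symmetriser of $\lambda$.

This is the irreducible representation of highest weight $\lambda$ if $\lambda$ has at most $n$ parts, and it is zero otherwise. We have $V_\lambda(n)\subseteq V_\lambda(n+1)$.

We use Essert's theorem [Es] that $H_j(\Gamma_{n+1},\Gamma_n;\mathbb Z)=0$ for $n\ge\max(j,2)$.

**Theorem 3.4.** *For $n\ge2d+3$ and every partition $\lambda$, the map*
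$$H_d(\Gamma_n;V_\lambda(n))\to H_d(\Gamma_{n+1};V_\lambda(n+1))$$
*is an isomorphism.*

*Proof.* We may assume that $F$ is finitely generated. Since $\mathfrak{sp}_{2n}=\mathrm{Sym}^2W_n$, a non-zero $V_\lambda(n)$ has depth at least $m/2$. If $m>2d$, both groups vanish by Theorem 3.2. So assume that $m\le2d$, and put $M_n=V_\lambda(n)^*$. We first compare the current groups $\mathbf G_n$, then the spaces $\mathcal H^q_n$.

By the first fundamental theorem of invariant theory, the invariant linear forms on $W_n^{\otimes2p}\otimes W_n^{\langle m\rangle}$ are spanned by the complete contractions which pair no two of the last $m$ factors. If $n\ge p+m/2$, these are linearly independent. To see this, evaluate them on tensors of symplectic basis vectors, using a different hyperbolic pair for each pair of factors. So restriction from $n+1$ to $n$ is bijective on invariant forms.

The cochain groups computing (1) are obtained from these spaces of forms by direct sums, tensor products over the embeddings $\sigma$, and projectors independent of $n$. As $n\ge2d+3$, restriction is bijective on cochains of degree at most $d+3$. Therefore
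$$H^p(\mathbf G_{n+1};M_{n+1})\cong H^p(\mathbf G_n;M_n)\qquad\text{for } p\le d+2.\tag{3}$$
This includes the case of trivial coefficients.

Restriction also gives a map $\mathcal K_{n+1}\to\mathcal K_n$ of the complexes from Proposition 1.4. We show by induction on $q\le d$ that $\mathcal H^q_{n+1}\to\mathcal H^q_n$ is bijective. By Theorem 2.4, these modules are trivial. So truncation gives an exact sequence
$$0\to\mathbb H^q(\mathbf G_n;\tau_{<q}\mathcal K_n)\to H^q(\Gamma_n;k)\to\mathcal H_n^q\to\mathbb H^{q+1}(\mathbf G_n;\tau_{<q}\mathcal K_n)\to H^{q+1}(\Gamma_n;k),$$
and likewise for $n+1$.

Restriction is bijective on the two hypercohomology groups, by the induction hypothesis and (3). It is bijective on the two group cohomology terms by Essert's theorem. The five lemma completes the induction.

Finally,
$$H^d(\Gamma_n;M_n)=\mathbb H^d(\mathbf G_n;\tau_{\le d}\mathcal K_n\otimes M_n).$$
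This is computed by a spectral sequence with terms $H^p(\mathbf G_n;M_n)\otimes\mathcal H_n^q$, where $q\le d$. Restriction is bijective on these terms for $p\le d+2$, and hence on the abutment in degree $d$. Dualising proves the theorem. ∎
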